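# Tilting bundles on flag varieties of classical type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every flag variety $G/P$ of a classical group has a full strong exceptional collection of equivariant vector bundles, and hence a tilting bundle. We also prove the two conjectures of Kuznetsov and Polishchuk about their collections on orthogonal Grassmannians: these collections are full, and they consist of vector bundles with strong blocks.

## 1. Introduction

We work over $\mathbb C$. A sequence $E_1,\dots,E_n$ in $D^b(X)$ is *exceptional* if $\mathrm{Ext}^\bullet(E_i,E_i)=\mathbb C$ and $\mathrm{Ext}^\bullet(E_i,E_j)=0$ for $i>j$. It is *full* if it generates $D^b(X)$, and *strong* if $\mathrm{Ext}^{\neq0}(E_i,E_j)=0$ for all $i,j$.

A conjecture that grew out of the work of Beilinson and Kapranov says that every $G/P$ has a full exceptional collection of vector bundles [KP, Conjecture 1.1].

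### Previous results

- Beilinson [Be] and Kapranov [Ka] found full strong collections of vector bundles in type $A$ and on quadrics.
- Kuznetsov and Polishchuk [KP] constructed exceptional collections of the expected length in types $B,C,D$. They conjectured that these are full (Conjecture 1.6), and that they consist of vector bundles and have strong blocks (Conjecture 1.9). They proved the second conjecture for maximal isotropic Grassmannians.
- In type $C$, fullness was proved by Fonarev [F] for Lagrangian Grassmannians. Guseva and Novikov [GN] then proved fullness and local freeness for all symplectic Grassmannians.
- Among orthogonal Grassmannians, full collections of vector bundles were known for quadrics, for Grassmannians of isotropic planes [K2, KS], and for spinor varieties of dimension at most 15 [K1, BFS]. See the list in [GN].
- Samokhin and van der Kallen [SK] constructed full exceptional collections on every $G/P$. Their objects are complexes that are not known to be sheaves in general.

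### New results

**Theorem A.** *Let $G$ be a simply connected semisimple group whose simple factors have type $A$, $B$, $C$ or $D$, and let $P$ be any parabolic subgroup. Then $G/P$ has a full strong exceptional collection of equivariant vector bundles. In particular, it has a tilting bundle.*

This settles the conjecture for all classical groups. Strongness is more than the conjecture asks for. To our knowledge it is new in type $C$ as well, even for the series of Lagrangian Grassmannians. We do not treat the exceptional groups.

**Theorem B.** *Conjectures 1.6 and 1.9 of [KP] hold in the remaining types $B$ and $D$.*

### Method

Our use of direct images follows Salač's treatment of the $k$-Dirac complexes [Sa]. He obtains them as direct images of a relative de Rham complex, and proves exactness by expanding in weighted jets along one compact fibre. In each degree the relative complex becomes a Koszul complex, whose direct image is computed by Bott's theorem.

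Two steps of our proof resemble this argument.

1. In §3 we take the direct image of the Koszul complex with coefficients in an unknown object. We keep track of variables of weight two as well as weight one, and obtain a criterion for fullness.
2. In §4 we embed an isotropic Grassmannian $X$ in a larger one and expand an irreducible bundle along $X$. The Taylor coefficients are the duals of our exceptional bundles. A Koszul complex and Bott's theorem compute their cohomology.

Several other ideas are borrowed. Direct images of Koszul complexes are also the basis of the Kempf–Lascoux–Weyman method [W]. The weight-two variables are handled as cohomology operators and support varieties [Gu, E, AB]. Proposition 6 is in the spirit of Teleman's quantization theorem [T]. Our index sets are the "big blocks" of [KP], placed at different twists.

## 2. Notation and standard facts

Let $V$ have dimension $N$ and a nondegenerate form, symmetric ($\varepsilon=1$) or skew ($\varepsilon=-1$). Let $G=\mathrm{Spin}(V)$ or $\mathrm{Sp}(V)$. Let $X$ be the variety of isotropic $k$-planes, $k\ge1$, with tautological bundle $U$. Put
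$$S=U^\perp/U,\qquad \mathcal O(1)=\det U^\vee,\qquad s=N-2k,\qquad r=N-k-\varepsilon .$$
In the orthogonal case we assume $s=1$ or $s\ge3$. This covers all maximal parabolics, because $\mathrm{OGr}_+(n,2n)\cong\mathrm{OGr}(n-1,2n-1)$.

The irreducible equivariant bundles on $X$ are the bundles $\Sigma^\alpha U^\vee\otimes S^\mu$. Here $\alpha_1\ge\dots\ge\alpha_k$, and $\mu$ is a dominant weight of $\mathfrak{so}_s$ or $\mathfrak{sp}_s$. The entries of $(\alpha,\mu)$ are all integers or, in the orthogonal case, possibly all in $\frac12+\mathbb Z$. If $s\le1$, then $\mu$ is empty and we set $\mu_1=0$. We write $S^\mu(c)$ when $\alpha=(c,\dots,c)$.

Call an integer $b\ge0$ *admissible* if $\varepsilon=1$ or $b$ is even. Let $M_b$ be the set of dominant $\mu$ with entries in $\frac b2+\mathbb Z$ and $\mu_1\le\frac b2$. It is closed under duality, and $M_b\subset M_{b+2}$. Let $\mathrm{Box}(h,w)$ be the set of partitions with at most $h$ rows and $w$ columns; it is empty if $w<0$.

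For $0\le t\le k$ with $k-t$ admissible, a partition $\lambda$ with at most $t$ rows, and $\mu\in M_{k-t}$, put
$$I_t^{\lambda,\mu}=\Sigma^\lambda U^\vee\otimes\big(S^\mu(\tfrac{k-t}2)\big)^\vee .$$
Theorem A will follow from this explicit statement.

**Theorem C.** *For each such $t$, each $\lambda\in\mathrm{Box}(t,r-t)$ and each $\mu\in M_{k-t}$, there is an equivariant vector bundle $E_t^{\lambda,\mu}$ with the following properties. Its composition factors are one copy of $I_t^{\lambda,\mu}$ and some $I_t^{\kappa,\mu'}$ with $\kappa\subsetneq\lambda$. Ordered first by $t$ and then by $|\lambda|$, these bundles form a full strong exceptional collection on $X$.*

For $k=1$ these are the collections of Beilinson and Kapranov.

A sheaf is called *acyclic* if all its cohomology vanishes. The functor $R\Gamma$ commutes with direct sums and has finite amplitude. We may therefore use infinite right resolutions, and decreasing filtrations whose $p$-th step lies in degrees $\ge p-\mathrm{const}$, as if they were finite.

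We also use the following consequence of Nakayama's lemma, applied one parameter at a time.

**(N)** Take a $\mathbb Z$- or $\mathbb Z/2$-graded complex over a regular local ring, with finitely generated cohomology in each degree. If its tensor product with the Koszul resolution of the residue field is exact, then it is exact.

**Lemma 1.** *If $\alpha_k\ge\mu_1$, then $\Sigma^\alpha U^\vee\otimes S^\mu$ has no higher cohomology. This bundle is acyclic in each of the following cases:*

1. *$\alpha_k+j=|\mu_j|$ for some $1\le j\le\lfloor s/2\rfloor$;*
2. *$s\ge2$ and $\alpha_{k-j+1}+j=\mu_1$ for some $1\le j\le k$;*
3. *$\mu=0$, $\alpha$ is integral, and $k-r\le\alpha_k\le-1$.*

*Proof.* Apply Bott's theorem with $\rho_i=(N+1-\varepsilon)/2-i$. If $\alpha_k\ge\mu_1$, the weight is dominant. In cases 1 and 2, two coordinates of $(\alpha,\mu)+\rho$ have the same absolute value. In case 3, $|\alpha_k+\rho_k|$ equals some $\rho_i$ with $i>k$, or it is $0$ and the type is $C$. ∎

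For a vector space $K$ of dimension $h\le k$, put
$$R_K=\mathrm{Sym}(K\otimes U^\vee)=\bigoplus_\nu\Sigma^\nu K\otimes\Sigma^\nu U^\vee .$$
Let $Z_K=\mathrm{Sym}^2K$ if $\varepsilon=1$, and $Z_K=\Lambda^2K$ if $\varepsilon=-1$. The form on $V$ embeds $Z_K$ in $\mathrm{Sym}^2(K\otimes V)$. Let $A_K(V)$ be the quotient of $\mathrm{Sym}(K\otimes V)$ by these quadrics. Write $V^\nu$ for the irreducible $G$-module of highest weight $\nu$.

**Lemma 2.**

(a) *The map $V\cong V^\vee\to U^\vee$ induces $R\Gamma(X,R_K)=A_K(V)=\bigoplus_\nu\Sigma^\nu K\otimes V^\nu$.*

(b) *If $h=k$, a basis of $Z_K$ is a regular sequence.*

(c) *If $h=k$ and $\Phi$ is a polynomial functor, the tautological map $K\otimes R_K\to U\otimes R_K$ induces an injection $\Phi(K)\otimes R_K\to\Phi(U)\otimes R_K$. Its image is the sum of all summands $\Sigma^\alpha U^\vee$ with $\alpha_k\ge0$.*

*Proof.* Part (a) is Bott's theorem together with Weyl's description of $V^\nu$ by traceless tensors [FH, §§17.3, 19.5].

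For (b), the zero set of the quadrics is the image of the total space of $\mathrm{Hom}(K,U)$. That space has dimension $k^2+\dim X=kN-\dim Z_K$.

For (c), work in one fibre and invert the determinant. This gives
$$\Phi(K)\otimes R_K\subset\Phi(U)\otimes R_K\subset\Phi(U)\otimes R_K[\det{}^{-1}]=\Phi(K)\otimes R_K[\det{}^{-1}].$$
By Peter–Weyl, $R_K[\det^{-1}]=\bigoplus_\alpha\Sigma^\alpha K\otimes\Sigma^\alpha U^\vee$, summed over all dominant $\alpha\in\mathbb Z^k$. So the first space is exactly the part of the last with $\alpha_k\ge0$. ∎

Now let $b$ be admissible, and let $B$ be a $b$-dimensional space with a nondegenerate form of the same symmetry as $V$. Then $B\otimes V$ is a quadratic space. Let $\mathbb S$ be a nonzero finite-dimensional $\mathbb Z/2$-graded module over its Clifford algebra. The group $G$ acts on $\mathbb S$ through the spin group.

Let $\Delta_b\subset\mathbb S\otimes\mathcal O_X$ be the subbundle killed by $B\otimes U$. Multiplication by the tautological element $x\in(B\otimes U^\vee)\otimes(B\otimes U)$ makes $R_B\otimes\mathbb S$ a complex, graded by degree in $R_B$. We call it the *Clifford complex*. For $b=1$, compare [Ka] and [Sh].

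**Lemma 3.** *The Clifford complex is a locally split right resolution of $\Delta_b$. The bundle $\Delta_b$ is a direct sum of the bundles $S^\mu(-b/2)$ with $\mu\in M_b$, and each of them occurs.*

*Proof.* At a point, split $V=U\oplus S\oplus U^\vee$. Then $\mathbb S=\Lambda(B\otimes U)\otimes\mathbb S'$, where $B\otimes U$ acts by wedge product and $\mathbb S'$ is a Clifford module for $B\otimes S$. The fibre of the Clifford complex is therefore a Koszul complex, with cohomology $\Lambda^{\rm top}(B\otimes U)\otimes\mathbb S'$ in degree zero.

On this space the nilradical of the stabilizer acts by zero, and $\mathfrak{gl}(U)$ acts by $\frac b2\mathrm{tr}$. If $\varepsilon=1$, then $\mathbb S'$ is, up to multiplicity, the $b$-th tensor power of the sum of the spin representations. If $\varepsilon=-1$, it is $\Lambda(S)^{\otimes b/2}$ up to multiplicity. So all its highest weights lie in $M_b$.

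For $b=2$ it has the same constituents as $\Lambda(S)$, so all of $M_2$ occurs. The general case follows by taking Cartan products. ∎

Multiplicities of summands will never matter, so the choice of $\mathbb S$ is irrelevant. Tensoring Clifford modules shows that we may write $\Delta_b\otimes\Delta_{b'}=\Delta_{b+b'}$.

## 3. A criterion for fullness

For $\mathcal F\in D^b(X)$ and $0\le h\le k$, consider the property
$$\mathsf V_h(\mathcal F):\qquad R\Gamma(X,\mathcal F\otimes\Sigma^\nu U^\vee)=0\ \text{ for all partitions }\nu\text{ with at most }h\text{ rows}.$$
Since $\mathcal O(1)$ is ample, $\mathsf V_k(\mathcal F)$ implies $\mathcal F=0$.

**Proposition 4.** *Let $1\le h\le k$. Assume $\mathsf V_{h-b}(\mathcal F\otimes\Delta_b)$ for all admissible $b$ with $1\le b\le h$. Then $\mathsf V_h(\mathcal F)$ holds under either of the following conditions.*

(a) *$R\Gamma(\mathcal F\otimes\Sigma^\nu U^\vee)=0$ for all $\nu\in\mathrm{Box}(h,r-h)$.*

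(b) *$R\Gamma(\mathcal F\otimes\Sigma^\nu U^\vee)=0$ for all $\nu\in\mathrm{Box}(h,r-h-1)$, and $\mathsf V_{h-1}(\mathcal F(-1))$ holds.*

*Proof.* Let $\dim K=h$ and $Z=Z_K$. By *$K$-degree* we mean the degree under the scalars of $\mathrm{GL}(K)$.

**Step 1: the direct image of the Koszul complex.** Let $\mathcal K=(R_K\otimes\Lambda(K\otimes V),\partial)$ be the Koszul complex of $K\otimes V\to K\otimes U^\vee$, with $\Lambda^i$ in degree $-i$. The inclusion $\Lambda(K\otimes U^\perp)\subset\mathcal K$ is a quasi-isomorphism.

Represent $\mathcal F$ by a bounded complex of vector bundles. Let $(T,d)$ be the Čech complex of $\mathcal F\otimes\mathcal K$ for a finite affine cover. It is a bounded complex of $\mathrm{GL}(K)$-modules with finite-dimensional cohomology. Up to shift, the weight space of $H(T)$ of weight $(i_1,\dots,i_h)$ is
$$H^\bullet(\mathcal F\otimes\Lambda^{i_1}U^\perp\otimes\dots\otimes\Lambda^{i_h}U^\perp).$$

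In case (a), put $w=N-k$, the rank of $U^\perp$. In case (b), put $w=N-k-1$. In both cases, all weights of $H(T)$ have coordinates at most $w$. Indeed, $\Lambda^{N-k}U^\perp=\mathcal O(-1)$. So a weight space with a coordinate $N-k$ is a weight space of the same construction for $\mathcal F(-1)$ and $h-1$, and it vanishes in case (b).

**Step 2: the variables of weight two.** For $z=\sum z_{ij}e_i\otimes e_j\in Z$, put
$$\sigma_z=\sum_{i,j,l}z_{ij}\,(e_i\otimes u_l^\vee)\otimes(e_j\otimes u_l)\in R_K\otimes\Lambda^1(K\otimes V),$$
where $u_l$ and $u_l^\vee$ are dual local frames of $U$ and $U^\vee$. This is a global section, and $\partial\sigma_z=0$ because $U$ is isotropic. Multiplication by the $\sigma_z$ gives operators of degree $-1$ on $T$. They anticommute with each other and with $d$.

Choose dual bases $z_i$ of $Z$ and $\chi_i$ of $Z^\vee$, and place the $\chi_i$ in cohomological degree 2. Form the $\mathrm{GL}(K)$-equivariant complex
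$$\widehat T=\Big(T\otimes\mathrm{Sym}\,Z^\vee,\ d+\sum_i\chi_i\sigma_{z_i}\Big).$$
The filtration by powers of the ideal $(\chi_i)$ is finite in each cohomological degree. The first page of its spectral sequence is $H(T)\otimes\mathrm{Sym}\,Z^\vee$. Hence $H(\widehat T)$ is finitely generated over $\mathrm{Sym}\,Z^\vee$, and all its weights have coordinates at most $w$.

**Step 3: $H(\widehat T)$ is finite-dimensional.** By (N), it suffices to show that the $\mathbb Z/2$-graded complex $(T,d+\sigma_z)$ is exact for every $z\ne0$.

Write $K=K'\oplus B$ with $z\in B\otimes B$ nondegenerate. Then $b=\dim B\ge1$ is admissible. Let $\xi\otimes v\in B^\vee\otimes V$ act on $\Lambda(B\otimes V)$ by contraction plus wedge product with $z(\xi)\otimes v$. This makes $\Lambda(B\otimes V)$ a Clifford module, and the differential of its Clifford complex is $\partial+\sigma_z$.

So $(\mathcal K,\partial+\sigma_z)$ is the tensor product of a Clifford complex with the Koszul complex $\mathcal K'$ attached to $K'$. By Lemma 3, $(T,d+\sigma_z)$ is quasi-isomorphic to the Čech complex of $\mathcal F\otimes\Delta_b\otimes\mathcal K'$. Now $\mathcal K'$ is a bounded complex of sums of copies of $R_{K'}$. So this Čech complex is exact, by $\mathsf V_{h-b}(\mathcal F\otimes\Delta_b)$.

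**Step 4: the lowest $K$-degree.** Suppose $\mathsf V_h(\mathcal F)$ fails. Choose $\nu$ with at most $h$ rows and of minimal size such that $R\Gamma(\mathcal F\otimes\Sigma^\nu U^\vee)\ne0$. The terms of $\mathcal K$ in $K$-degree $n$ are $(R_K)_{n-i}\otimes\Lambda^i(K\otimes V)$. So the lowest $K$-degree of $H(T)$ is $|\nu|$, and $\Sigma^\nu K$ occurs in that degree.

On the other hand, $T$ is quasi-isomorphic to the Koszul complex $\widehat T\otimes\Lambda Z^\vee$. In particular $H(\widehat T)\ne0$. By Step 3 it has a lowest $K$-degree $e$. Consider the spectral sequence with first page $H(\widehat T)\otimes\Lambda Z^\vee$. Since $Z^\vee$ has $K$-degree $-2$, the lowest $K$-degree occurs only in the top exterior power, so it survives. Thus the lowest-degree part of $H(T)$ is
$$H(\widehat T)_e\otimes\det Z^\vee=H(\widehat T)_e\otimes(\det K)^{-(h+\varepsilon)}.$$
Therefore $\nu_1\le w-h-\varepsilon$. This bound is $r-h$ in case (a) and $r-h-1$ in case (b), a contradiction. ∎

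## 4. The bundles and their cohomology

Fix $0\le t\le k$ with $a=k-t$ admissible, and put $c=a/2$. Let $L$ have dimension $t$, and let $W=L^\vee$. Let $\widetilde V=L\oplus V\oplus W$ be the orthogonal sum of $V$ and the hyperbolic space $L\oplus W$.

Let $\widetilde X$ be the variety of isotropic $k$-planes in $\widetilde V$. Tildes denote the objects of §2 on $\widetilde X$. Let $G_W\subset\widetilde G$ be the connected subgroup with Lie algebra $\mathfrak{gl}(W)$. Consider the locally closed subvariety
$$Y=\{\widetilde U\in\widetilde X:\ \widetilde U\subset L\oplus V,\ \ \widetilde U\cap L=0\}.$$
Projection to $V$ gives a map $\pi:Y\to X$, which identifies $Y$ with the total space of $\mathrm{Hom}(U,L)$. Thus $\pi_*\mathcal O_Y=\mathrm{Sym}(W\otimes U)$ and $\widetilde U|_Y=\pi^*U$.

At a point $U\subset V$ we have $\widetilde S=L\oplus S\oplus W$. For $\mu\in M_a$, let $\tilde\mu=(c,\dots,c,\mu)$, where the first $t$ coordinates correspond to the weights of $L$. For $\lambda\in\mathrm{Box}(t,r-t)$ define
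$$\mathcal P_\mu=\widetilde S^{\tilde\mu}(c)\otimes(\det W)^{c},\qquad F_t^{\lambda,\mu}=\mathrm{Hom}_{G_W}\big(\Sigma^\lambda W,\ \pi_*(\mathcal P_\mu|_Y)\big),\qquad E_t^{\lambda,\mu}=(F_t^{\lambda,\mu})^\vee .$$

**Lemma 5.** *$E_t^{\lambda,\mu}$ is an equivariant vector bundle with the composition factors stated in Theorem C.*

*Proof.* The stabilizer of $L$ in $\widetilde G$ acts transitively on $Y$. A composition series of one fibre gives a filtration of $\mathcal P_\mu|_Y$ with factors $\Sigma^\beta W\otimes\pi^*S^{\mu'}(c)$. These factors are found by restricting $\widetilde S^{\tilde\mu}\otimes(\det W)^c$ to the Levi subalgebra that preserves $L\oplus S\oplus W$.

All weights of $\widetilde S^{\tilde\mu}$ have coordinates in $[-c,c]\cap(c+\mathbb Z)$. So $\beta$ is a partition and $\mu'\in M_a$. The part with $\beta=0$ is the irreducible Levi module generated by the highest weight vector, so it is one copy of $S^\mu$.

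Now apply $\pi_*$ and take the $\Sigma^\lambda W$-component. The factor $(\beta,\mu')$ contributes $\Sigma^{\lambda/\beta}U\otimes S^{\mu'}(c)$. The lemma follows by dualizing. ∎

Let $K$ have dimension $k$. The linear forms $K\otimes L\to K\otimes\widetilde U^\vee$ define a Koszul complex $(\Lambda(K\otimes L)\otimes\widetilde R_K,\partial)$ on $\widetilde X$. These forms vanish on $Y$. So for every bundle $\mathcal E$ on $\widetilde X$ there is a restriction map
$$\mathrm{res}_{\mathcal E}:\ R\Gamma\big(\widetilde X,\ \mathcal E\otimes\Lambda(K\otimes L)\otimes\widetilde R_K\big)\longrightarrow R\Gamma\big(Y,\ \mathcal E\otimes\widetilde R_K\big).$$

**Proposition 6.** *For $\mathcal E=\mathcal P_\mu$, this map is an isomorphism on the $\Sigma^\lambda W$-component whenever $\lambda_1\le r-t$.*

*Proof.* Let $\mathcal N=\Lambda(\widetilde U\otimes L)$ be the Koszul complex of the pairing $\widetilde U\otimes L\to\mathcal O$. This pairing vanishes on $Y$, so there are natural maps
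$$\theta_{\mathcal E}:R\Gamma(\widetilde X,\mathcal E\otimes\mathcal N)\to R\Gamma(Y,\mathcal E).$$
The tautological map of Lemma 2(c) gives a map of complexes
$$\iota:\Lambda(K\otimes L)\otimes\widetilde R_K\to\mathcal N\otimes\widetilde R_K,$$
and $\mathrm{res}_{\mathcal E}=\theta_{\mathcal E\otimes\widetilde R_K}\circ\iota$.

**Step 1: $\iota$ induces an isomorphism on $R\Gamma(\widetilde X,\mathcal E\otimes-)$ for $\mathcal E=\mathcal P_\mu$ and for $\mathcal E=\mathcal O$.**

By Lemma 2(c), $\iota$ is injective, and the terms of its cokernel are sums of bundles $\Sigma^\alpha\widetilde U^\vee$ with $\alpha_k\le-1$. Also $\alpha_k\ge-t$, since $\dim L=t$.

Put $j=-\alpha_k$. Then $(\alpha_k+c)+j=c=\tilde\mu_j$. So $\mathcal P_\mu\otimes\Sigma^\alpha\widetilde U^\vee$ is acyclic by Lemma 1(1). The same argument, with $c$ and $\tilde\mu$ replaced by $0$, applies to $\mathcal O$.

**Step 2: for a partition $\nu$, the cohomology of the cone of $\theta_{\Sigma^\nu\widetilde U^\vee}$ contains only modules $\Sigma^\lambda W$ with $\lambda$ a partition and $\lambda_1>\nu_k+r-k$.**

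By Step 1, this cone is the $\Sigma^\nu K$-component of the cone of $\mathrm{res}_{\mathcal O}$. By Lemma 2(a), the source of $\mathrm{res}_{\mathcal O}$ is the Koszul complex $\Lambda(K\otimes L)\otimes A_K(\widetilde V)$.

Modulo $K\otimes L$, the quadrics defining $A_K(\widetilde V)$ become those defining $A_K(V)$. By Lemma 2(b), a basis of $K\otimes L$ together with these quadrics is a homogeneous regular sequence. So the source is $A_K(V)\otimes\mathrm{Sym}(K\otimes W)$.

The function $e\otimes w\in K\otimes W$ restricts on $Y$ to $\pm\sum_l(e\otimes u_l^\vee)(w\otimes u_l)$. Thus, up to signs, $\mathrm{res}_{\mathcal O}$ is $R\Gamma(X,-)$ applied to the tautological map
$$\mathrm{Sym}(W\otimes K)\otimes R_K\to\mathrm{Sym}(W\otimes U)\otimes R_K .$$
By Lemma 2(c), this map is injective. The $\Sigma^\nu K\otimes\Sigma^\lambda W$-component of its cokernel is the sum of those $\Sigma^\alpha U^\vee\subset\Sigma^\nu U^\vee\otimes\Sigma^\lambda U$ with $\alpha_k\le-1$. They satisfy $\alpha_k\ge\nu_k-\lambda_1$. By Lemma 1(3), they are acyclic when $\lambda_1\le\nu_k+r-k$.

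**Step 3: conclusion.**

By Lemma 3, $\mathcal P_\mu$ is a summand of $\widetilde\Delta_a(a)\otimes(\det W)^c$. This bundle has a right resolution with terms
$$\big(\widetilde{\mathbb S}\otimes(\det W)^c\big)\otimes\mathrm{Sym}^j(\mathbb C^a\otimes\widetilde U^\vee)(a).$$
The first factor is a polynomial representation of $\mathrm{GL}(W)$, since its weights have integer coordinates in $[0,a]$. After tensoring with $\widetilde R_K$, the second factor is a sum of bundles $\Sigma^\nu\widetilde U^\vee$ with $\nu_k\ge a$.

Tensoring with a polynomial representation cannot shorten the first row of a partition. By Step 2, the cone of $\theta_{\mathcal P_\mu\otimes\widetilde R_K}$ therefore involves only $\lambda$ with $\lambda_1>a+r-k=r-t$. Together with Step 1, this proves the proposition. ∎

**Proposition 7.** *Let $E=E_t^{\lambda,\mu}$ and $I'=I_{t'}^{\lambda',\mu'}$, where $\lambda'$ is any partition with at most $t'$ rows.*

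(a) *$\mathrm{Ext}^{>0}(E,I')=0$.*

(b) *If $t'<t$, then $\mathrm{Hom}(E,I')=0$.*

(c) *If $t'=t$, then the $G$-module $\mathrm{Hom}(E,I')$ is a sum of modules $V^\nu$ with $|\nu|=|\lambda'|-|\lambda|$. In particular, it is zero if $|\lambda'|<|\lambda|$.*

*Proof.* Put $a'=k-t'$ and $c'=a'/2$. Write $K=K'\oplus B$, where $\dim K'=t'$ and $B$ is an $a'$-dimensional space with a form as in Lemma 3.

Let $\mathbb S$ be a Clifford module for $B\otimes V$. Then $\widetilde{\mathbb S}=\Lambda(B\otimes L)\otimes\mathbb S$ is a Clifford module for $B\otimes\widetilde V$, with $B\otimes L$ acting by wedge product and $B\otimes W$ by contraction. Let $G_W$ act on it through its natural action on $\Lambda(B\otimes L)$. This is the spin action twisted by $(\det W)^{-c'}$.

On $\widetilde X$, tensor together $\mathcal P_\mu$, the Koszul complex $\Lambda(K'\otimes L)\otimes\widetilde R_{K'}$, and the Clifford complex $\widetilde R_B\otimes\widetilde{\mathbb S}$. The result is
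$$C=\mathcal P_\mu\otimes\Lambda(K\otimes L)\otimes\widetilde R_K\otimes\mathbb S .$$
Split the tautological element as $x=x_L+x_V+x_W$, according to $\widetilde V=L\oplus V\oplus W$. Then $x_W$ is the Koszul differential for $B\otimes L$, up to a nonzero scalar that we absorb. So the differential of $C$ is $\partial+x_V+x_L$.

The coefficients of $\partial$ vanish on $Y$. Hence killing the positive exterior powers and restricting to $Y$ is a chain map from $C$ to
$$C_Y=\big(\mathcal P_\mu|_Y\otimes\pi^*R_K\otimes\mathbb S,\ x_V\big).$$

Filter both complexes by the total degree $p$ in $B\otimes\widetilde U^\vee$ and $B\otimes L$. The operator $\partial$ preserves $p$, while $x_V$ raises it by one and $x_L$ by two. The $p$-th step of the filtration lies in cohomological degrees $\ge p-kt$. On the associated graded complexes, our map induces $\mathrm{res}_{\mathcal P_\mu}\otimes\mathrm{id}_{\mathbb S}$, up to shifts. By Proposition 6, $R\Gamma(C)$ and $R\Gamma(C_Y)$ have the same $\Sigma^\lambda W$-component.

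Applying Lemma 3 on both $X$ and $\widetilde X$, we obtain a $G\times\mathrm{GL}(K')$-equivariant isomorphism
$$R\Gamma\big(X,\ F_t^{\lambda,\mu}\otimes\Delta_{a'}\otimes R_{K'}\big)\ \cong\ \mathrm{Hom}_{G_W}\Big(\Sigma^\lambda W,\ R\Gamma\big(\widetilde X,\ \mathcal Q\otimes\Lambda(K'\otimes L)\otimes\widetilde R_{K'}\big)\Big),\tag{1}$$
where $\mathcal Q=\mathcal P_\mu\otimes\widetilde\Delta_{a'}\otimes(\det W)^{-c'}$. The left side contains $\Sigma^{\lambda'}K'\otimes R\mathrm{Hom}(E,I')$ as a direct summand.

The bundle $\mathcal Q\otimes\widetilde R_{K'}$ is a direct sum of irreducible bundles
$$\Sigma^\nu\widetilde U^\vee\otimes\widetilde S^\delta(c-c'),$$
where $\delta_1\le c+c'$ and the partition $\nu$ ends in $a'$ zeros. Put $j=\delta_1-(c-c')$, so that $j\le a'$. There are two cases.

- If $j\le0$, the bundle has no higher cohomology, by Lemma 1. This includes the case $\operatorname{rk}\widetilde S\le1$, since then $t=0$ and $c\ge c'$.
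- If $j>0$, then $j$ is an integer in $[1,a']$, and the bundle is acyclic by Lemma 1(2).

The Koszul complex lies in degrees $\le0$. Hence so does the right side of (1), which proves (a).

If $t'<t$, then $c<c'$, so $j>0$ always. This proves (b).

If $t'=t$, only the summands of $\mathcal Q$ with $\delta=0$ contribute. These are equivariantly trivial. So the $H^0$ of the complex on $\widetilde X$ is a sum of copies of
$$A_{K'}(\widetilde V)/(K'\otimes L)=A_{K'}(V)\otimes\mathrm{Sym}(K'\otimes W).$$
The $\Sigma^\lambda W$-component of this module is $A_{K'}(V)\otimes\Sigma^\lambda K'$. Taking $K'$-degree $|\lambda'|$ and using Lemma 2(a) gives (c). ∎

## 5. Proofs of Theorems C and A

**Proof of Theorem C.** Let $E=E_t^{\lambda,\mu}$ and $E'=E_{t'}^{\lambda',\mu'}$. By Lemma 5 and Proposition 7, we have $\mathrm{Ext}^{>0}(E,E')=0$ always, and $\mathrm{Hom}(E,E')=0$ if $t'<t$.

Suppose $t'=t$ and $|\lambda'|\le|\lambda|$. By Proposition 7(a) and (c),
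$$\mathrm{Hom}(E,E')\cong\mathrm{Hom}(E,I_t^{\lambda',\mu'}).$$
This space is zero if $|\lambda'|<|\lambda|$. If $|\lambda'|=|\lambda|$, it consists of equivariant maps. Its dimension is then at most the multiplicity of $I_t^{\lambda',\mu'}$ in $E$. That multiplicity is $1$ if $(\lambda',\mu')=(\lambda,\mu)$, and $0$ otherwise. Since $\mathrm{Hom}(E,E)\ne0$, the collection is exceptional and strong.

For later use, note that $V^\nu$ has no invariants when $\nu\neq0$. So the same computation gives the equivariant Ext groups:
$$\mathrm{Ext}_G^\bullet(E_t^{\lambda,\mu},I_t^{\lambda',\mu'})=\begin{cases}\mathbb C&\text{if }(\lambda',\mu')=(\lambda,\mu),\\0&\text{otherwise.}\end{cases}\tag{2}$$

It remains to prove fullness. An exceptional collection generates an admissible subcategory [Bo]. So it suffices to show that $\mathcal F=0$ whenever $R\Gamma(\mathcal F\otimes E)=0$ for all $E$ in the collection.

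For such an $\mathcal F$, Lemmas 3 and 5 and induction on $|\lambda|$ give
$$R\Gamma(\mathcal F\otimes\Delta_{k-t}\otimes\Sigma^\lambda U^\vee)=0\qquad\text{for }\lambda\in\mathrm{Box}(t,r-t).$$
We prove $\mathsf V_t(\mathcal F\otimes\Delta_{k-t})$ by induction on those $t$ for which $k-t$ is admissible. For $t=0$ it is the displayed vanishing. For $t\ge1$, apply Proposition 4(a) to $\mathcal F\otimes\Delta_{k-t}$. Its hypothesis holds by induction, because $\Delta_{k-t}\otimes\Delta_b=\Delta_{k-(t-b)}$.

For $t=k$ we obtain $\mathsf V_k(\mathcal F)$, so $\mathcal F=0$. ∎

**Proof of Theorem A.** External tensor products reduce the theorem to simple $G$. Then $G/P$ is a tower of Grassmann bundles over a point or over a variety covered by Theorem C.

Consider one step $p:\mathrm{Gr}(l,\mathcal E)\to X_0$, where $X_0$ has a full strong collection of bundles $E_i$. Let $Q_1,\dots,Q_n$ be the relative Kapranov collection [Ka, O]. The complex $Rp_*(Q_j^\vee\otimes Q_{j'})$ is zero for $j'<j$, is $\mathcal O$ for $j'=j$, and is a vector bundle for $j'>j$. The subcategories $p^*D^b(X_0)\otimes Q_j$ generate.

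So for any line bundle $\mathcal L$ on $X_0$, the bundles $p^*(E_i\otimes\mathcal L^j)\otimes Q_j$ form a full exceptional collection. By Serre vanishing, it is strong when $\mathcal L$ is sufficiently ample.

Finally, exceptional bundles are automatically equivariant for the simply connected group $G$ [P, Lemma 2.2]. ∎

## 6. The Kuznetsov–Polishchuk collections

From now on $\varepsilon=1$. In our notation, the blocks of [KP, §9] are the sets of irreducible bundles
$$\Big\{\Sigma^\lambda U^\vee\otimes S^\mu\big(t+\lceil b/2\rceil-b/2\big)\ :\ \lambda\in\mathrm{Box}(t,r-t-1),\ \mu\in M_b\Big\},\tag{3}$$
for $0\le t\le k$ and $b\in\{k-t-1,\,k-t\}$ with $b\ge0$. The set with $t=k$ is divided further according to the value of $\lambda_k$.

The exceptional objects of [KP] are the right dual collection of each block in the equivariant derived category. They are characterized by two conditions. They lie in the subcategory generated by the block, and their $\mathrm{Ext}_G^\bullet$ to the members of the block is as in (2). They generate the same subcategory of $D^b(X)$ as the block does.

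To prove fullness we must move spinor bundles from one twist to the next. In type $C$, Guseva and Novikov use staircase complexes to change twists [GN]. We use the following lemma.

**Lemma 8.**

(a) *$\mathsf V_h(\mathcal F)$ implies $\mathsf V_{h-b}(\mathcal F\otimes\Delta_b)$ for $b\le h$.*

(b) *Let $h+a=k$ with $a\ge2$. Then $\mathsf V_h(\mathcal F\otimes\Delta_a)$ and $\mathsf V_{h+1}(\mathcal F\otimes\Delta_{a-2})$ together imply $\mathsf V_h(\mathcal F(1)\otimes\Delta_a)$.*

*Proof.* Part (a) follows by resolving $\Delta_b$ by the Clifford complex.

For (b), write $K=K'\oplus B$ with $\dim K'=h$ and $\dim B=a$. Let $C=R_K\otimes\mathbb S$, with the Clifford differential $x_B$, graded by total degree in $R_K$. By hypothesis $R\Gamma(\mathcal F\otimes C)=0$. We must show that $R\Gamma(\mathcal F\otimes C(1))=0$.

The determinant $\det K\otimes\mathcal O(1)\subset R_K$ generates the sum of all components with $\nu_k\ge1$. This gives an exact sequence
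$$0\to C(1)[-k]\to C\to\overline C\to0,$$
where $\overline C$ consists of the components with $\nu_k=0$. So it suffices to show that $R\Gamma(\mathcal F\otimes\overline C)=0$.

Let $Q$ be the rank $k-1$ quotient bundle on the space $\mathbb P(K)$ of lines in $K$. By Borel–Weil, $\overline C$ is the derived direct image to $X$ of the complex $\mathrm{Sym}(Q\otimes U^\vee)\otimes\mathbb S$ on $X\times\mathbb P(K)$. Tensor this complex with $\mathcal F$ and push it forward to $\mathbb P(K)$ instead. The result has coherent cohomology. By (N), it is enough to show that for every line $\ell\subset K$,
$$R\Gamma\big(X,\ \mathcal F\otimes(R_{K/\ell}\otimes\mathbb S,\ x_B)\big)=0.\tag{4}$$

Choose an orthogonal decomposition $B=B'\oplus B''$ with $\dim B''=2$, and with $\ell\subset B''$ if $\ell\subset B$. Then $B'$ embeds in $K/\ell$. It has a complement $J$ of dimension $h+1$ that contains the image of $B''$.

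Filter by degree in $J$. The associated graded complex is $R_J$ tensored with the Clifford complex of $B'$. Up to shifts, it is quasi-isomorphic to $R_J\otimes\Delta_{a-2}$. So (4) follows from $\mathsf V_{h+1}(\mathcal F\otimes\Delta_{a-2})$. ∎

**Proof of Theorem B.**

*Fullness.* Suppose that $\mathcal F$ tensored with any bundle in (3) has no cohomology. Put
$$\mathcal F_{h,b}=\mathcal F\otimes\Delta_b\big(h+\lceil b/2\rceil\big).$$
Since $M_b\subset M_{b+2}$, we have
$$R\Gamma(\mathcal F_{h,b}\otimes\Sigma^\lambda U^\vee)=0\qquad\text{for }h+b\le k,\ \ \lambda\in\mathrm{Box}(h,r-h-1).$$
We prove $\mathsf V_h(\mathcal F_{h,b})$ for all $h+b\le k$. We use induction on $h$, and for each $h$ we treat even $b$ first. The case $h=0$ is the displayed vanishing.

Let $h\ge1$. Since $\mathcal F_{h,b}(-1)=\mathcal F_{h-1,b}$, the property $\mathsf V_{h-1}(\mathcal F_{h,b}(-1))$ holds by induction. By Proposition 4(b) and Lemma 8(a), it remains to check $\mathsf V_{h-1}(\mathcal F_{h,b}\otimes\Delta_1)$. There are three cases.

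- If $b$ is even, then $\mathcal F_{h,b}\otimes\Delta_1=\mathcal F_{h-1,b+1}$, and induction applies.
- If $b$ is odd and $h+b<k$, then $\mathcal F_{h,b}\otimes\Delta_1=\mathcal F_{h,b+1}$. This object satisfies $\mathsf V_h$ by the even case, and hence $\mathsf V_{h-1}$.
- If $b$ is odd and $h+b=k$, put $\mathcal F'=\mathcal F(h+\frac{b-1}2)$. Then $\mathcal F'\otimes\Delta_{b+1}=\mathcal F_{h-1,b+1}$ satisfies $\mathsf V_{h-1}$, and $\mathcal F'\otimes\Delta_{b-1}=\mathcal F_{h,b-1}$ satisfies $\mathsf V_h$. By Lemma 8(b), $\mathcal F'(1)\otimes\Delta_{b+1}=\mathcal F_{h,b}\otimes\Delta_1$ satisfies $\mathsf V_{h-1}$.

For $(h,b)=(k,0)$ we obtain $\mathsf V_k(\mathcal F(k))$, so $\mathcal F=0$.

*Local freeness and strongness of the blocks.* Take a block of (3), and put $t_0=k-b$, which is $t$ or $t+1$. After a twist by a line bundle, the block becomes
$$\{I_{t_0}^{\lambda,\mu}:\ \lambda\in\mathsf B,\ \mu\in M_b\},$$
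where $\mathsf B\subset\mathrm{Box}(t_0,r-t_0)$ is closed under taking subdiagrams. For the blocks with $t=k$, the twist also removes the $\lambda_k$ full columns.

By Lemma 5 and (2), the right dual collection is $\{E_{t_0}^{\lambda,\mu}:\lambda\in\mathsf B,\ \mu\in M_b\}$. By Theorem C, it consists of vector bundles and is strong.

*Spinor varieties of type $D_n$.* Here the blocks of [KP] are written using the rank $n$ tautological bundle $U_n$. They consist of the bundles $\Sigma^\lambda U_n^\vee(j)$, with $j\in\{t,t+\frac12\}$ and $\lambda\in\mathrm{Box}(t,n-2-t)$. On $\mathrm{OGr}(n-1,2n-1)$ there is an exact sequence $0\to U\to U_n\to\mathcal O\to0$. So these blocks generate the same subcategories as the blocks (3), and the collection is full. Conjecture 1.9 was proved for these varieties in [KP]. ∎

## References

[AB] L. Avramov, R.-O. Buchweitz, *Support varieties and cohomology over complete intersections*, Invent. Math. 142 (2000).

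[Be] A. Beilinson, *Coherent sheaves on $\mathbb P^n$ and problems of linear algebra*, Funct. Anal. Appl. 12 (1978).

[BFS] V. Benedetti, D. Faenzi, M. Smirnov, *Derived category of the spinor 15-fold*, J. Algebra 677 (2025).

[Bo] A. Bondal, *Representations of associative algebras and coherent sheaves*, Izv. Akad. Nauk SSSR Ser. Mat. 53 (1989).

[E] D. Eisenbud, *Homological algebra on a complete intersection, with an application to group representations*, Trans. Amer. Math. Soc. 260 (1980).

[F] A. Fonarev, *Full exceptional collections on Lagrangian Grassmannians*, arXiv:1911.08968.

[FH] W. Fulton, J. Harris, *Representation Theory: A First Course*, Springer, 1991.

[GN] L. Guseva, A. Novikov, *Full exceptional collections on the isotropic Grassmannians*, arXiv:2505.13005.

[Gu] T. Gulliksen, *A change of ring theorem with applications to Poincaré series and intersection multiplicity*, Math. Scand. 34 (1974).

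[K1] A. Kuznetsov, *Hyperplane sections and derived categories*, Izv. Math. 70 (2006).

[K2] A. Kuznetsov, *Exceptional collections for Grassmannians of isotropic lines*, Proc. London Math. Soc. 97 (2008).

[Ka] M. Kapranov, *On the derived categories of coherent sheaves on some homogeneous spaces*, Invent. Math. 92 (1988).

[KP] A. Kuznetsov, A. Polishchuk, *Exceptional collections on isotropic Grassmannians*, J. Eur. Math. Soc. 18 (2016), 507–574; arXiv:1110.5607.

[KS] A. Kuznetsov, M. Smirnov, *Residual categories for (co)adjoint Grassmannians of classical types*, Compos. Math. 157 (2021).

[O] D. Orlov, *Projective bundles, monoidal transformations, and derived categories of coherent sheaves*, Izv. Ross. Akad. Nauk Ser. Mat. 56 (1992).

[P] A. Polishchuk, *K-theoretic exceptional collections at roots of unity*, J. K-Theory 7 (2011).

[Sa] T. Salač, *$k$-Dirac complexes*, SIGMA 14 (2018), 012; arXiv:1705.09469.

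[Sh] S. Shah, *Semiorthogonal decompositions and components of derived categories of orthogonal Grassmannian fibrations*, arXiv:2604.12072.

[SK] A. Samokhin, W. van der Kallen, *Highest weight category structures on rep(B) and full exceptional collections on generalized flag varieties over $\mathbb Z$*, arXiv:2407.13653.

[T] C. Teleman, *The quantization conjecture revisited*, Ann. of Math. 152 (2000).

[W] J. Weyman, *Cohomology of Vector Bundles and Syzygies*, Cambridge University Press, 2003.
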